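# Universality of the sine kernel for random matrices with two independent groups of entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N\times N$ Hermitian random matrices whose entries can be divided into two mutually independent groups, each of positive proportion. Inside a group the dependence is arbitrary. We prove that if the entropy of the matrix falls short of that of the GUE by $o(N^2\log N)$, then the ratios of consecutive eigenvalue gaps, averaged over the spectrum, follow the sine process. Examples show that each of these conditions is sharp.

## 1 Introduction

Wigner and Dyson predicted that the level spacings of a large complicated Hamiltonian depend only on its symmetry type. For Hermitian matrices with independent entries, Johansson [J] confirmed this in the presence of a Gaussian component of order one. Erdős, Ramírez, Schlein and Yau [ERSY] used an entropy method to reduce the variance of this component to $N^{-3/4+\beta}$. The component was removed in [EPRSY, TV], and finite $2+\varepsilon$ moments are enough [A]. We refer to [EY] for this development.

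Independence of all entries is a convenience of the model and not a part of the prediction, so much effort has gone into weakening it. Universality is known for entries with decaying correlations [C, AEK, EKS], for sums of unitarily invariant matrices [CL], and for regular graphs [HHW, O]. The characterization of the sine process by loop equations [BH] has opened a further route, which reaches very sparse graphs [BCHHK]. All these results use detailed information on the joint law. One has to know what happens when a few entries are resampled, switched or rotated.

We ask how much independence universality really needs. Some is needed: the eigenvalues can be forced into an arithmetic progression by a law with a bounded density. We show that *a single independence relation suffices*. Divide the entries in any way into two groups of positive proportion, and suppose that the first group is independent of the second. A weak entropy bound then implies the sine kernel. We assume no smoothness, concentration, decay of correlations or symmetry. The matrix need not have a limiting spectral distribution, and we use no local law.

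The key observation is that each group can do something that the other cannot undo. The fine digits of the second group form a small perturbation. The first group makes the eigenvectors random, independently of this perturbation. In the basis of these eigenvectors, the perturbation turns out to be Gaussian. Thus the small Gaussian component that was assumed in [ERSY] is created by the matrix itself.

There are two obstacles. First, a few entries may be determined by all the others, so the central limit theorem has to be proved without any local resampling. Second, the entropy bound allows $o(N)$ eigenvectors to be frozen. The Gaussian component therefore exists only on a subspace, which has to be found.

Several ideas come from elsewhere. Extracting randomness from two independent weak sources goes back to Chor and Goldreich [CG]. Section 3 uses the optimality condition for maximum likelihood mixtures [L], and is in the spirit of the decompositions in [Au, E]. Proposition 5.1 is related to the central limit theorems for projections in [DF, JLV]. The subspace in Proposition 5.2 comes from a quantitative form of Flanders' argument [F]. Appendix B analyzes the kernel of [J] on Biane's curve [B], as in [CNV].

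Our conclusion is averaged over the spectrum. We do not treat a fixed energy, real symmetric matrices, or entries with a fixed finite set of values.

## 2 Main theorem and conditions

We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms and $\|\cdot\|$ for operator norms. The letters $W,W'$ denote standard Gaussian vectors. In a space of Hermitian matrices this means the GUE with density proportional to $e^{-|W|^2/2}$. Differential entropy is denoted by $h$, and $L=\log N$.

Let $H=(h_{ij})$ be an $N\times N$ Hermitian random matrix. We assume the following conditions.

* **(C1)** The pairs $i\le j$ are divided into two deterministic sets, each with at least $c_0N^2$ elements, where $c_0>0$ is fixed. The two corresponding families of entries are independent of each other.
* **(C2)** With $W$ independent of $H$,
$$\mathbb E|H|^2\le N^{2+o(1)},\qquad h(H+N^{-10}W)\ge -o(N^2\log N).$$

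Adding independent noise increases entropy. Hence the entropy bound holds if $H$ has a joint density bounded by $e^{CN^2}$. All of (C2) holds if the entropy of $H$ relative to the GUE is $o(N^2\log N)$.

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues. As there is no limiting density to unfold with, we use gap ratios [OH]. For $k\ge2$ and a function $O$ on the simplex $\{x\in[0,1]^k:\sum x_j=1\}$, set
$$O_i=O\Big(\frac{\lambda_{i+1}-\lambda_i}{\lambda_{i+k}-\lambda_i},\dots,\frac{\lambda_{i+k}-\lambda_{i+k-1}}{\lambda_{i+k}-\lambda_i}\Big),$$
with $O_i=0$ if this is undefined. Let $\langle O\rangle$ be the mean of the same quantity under the Palm measure of the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.

**Theorem 2.1.** *Assume (C1) and (C2). For every $k\ge 2$ and every continuous $O$,*
$$\frac1N\sum_{i=1}^{N-k}O_i\longrightarrow\langle O\rangle\qquad\text{in probability.}$$

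The theorem covers matrices with finite variances and bounded joint density whose upper triangular rows are independent. In particular, it covers such Wigner matrices. It also has the following consequence.

**Corollary 2.2.** *The conclusion holds if $(h_{ij})_{i\le j}$ is any Markov random field of bounded range with $\mathbb E|H|^2\le N^{2+o(1)}$ and $h(H)\ge-o(N^2\log N)$.*

*Proof.* Condition on a bounded number of rows in the middle. The entries above and below them become independent. The $O(N)$ fixed entries have entropy at most $O(NL)$, so by Markov's inequality the conditional law satisfies (C2) with probability $1-o(1)$. ∎

**Remark 2.3.** The conditions are sharp.

1. *Independence cannot be dropped.* Take Haar eigenvectors and independent eigenvalues, uniform within $N^{-2}$ of the points $j/\sqrt N$. Then $h(H)\ge-CN^2$, and all gaps are asymptotically equal.
2. *A group of size $o(N^2)$ is not enough.* The direct sum of the previous example and an independent GUE of size $o(N)$ satisfies (C2).
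3. *The order $N^2\log N$ is optimal.* The direct sum of independent GUE matrices of sizes $\theta N$ and $(1-\theta)N$ has independent entries, and its entropy in (C2) is at least $-C\theta N^2\log N$. Its spectrum is a superposition of two independent ones.

*Conventions.* Constants $C,c$ may depend on $c_0$. "With high probability" means with probability $1-o(1)$. We omit integer parts. The projection onto a subspace $\mathcal E$ is $P_{\mathcal E}$, and $\mathcal I$ denotes mutual information. Let $\gamma$ be the standard complex Gaussian measure on rectangular matrices, and let $D(X)$ be the entropy of the law of $X$ relative to $\gamma$. We use the entropy inequality
$$\mathbb E_\nu f\le D(\nu\|\nu')+\log\mathbb E_{\nu'}e^f,\qquad\text{and its consequence}\qquad \nu(\mathcal S)\le\frac{D(\nu\|\nu')+\log2}{\log(1/\nu'(\mathcal S))}.\tag{2.1}$$
Since Gaussians maximize entropy, any $Y\in\mathbb R^d$ with $d\le2N^2$ satisfies, under any conditioning,
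$$\mathbb E|Y|^2\le v^2N^{2+o(1)}\quad\Longrightarrow\quad h(Y\mid\cdot)\le d\log v+o(N^2L).\tag{2.2}$$

We make two reductions. First, we replace $H$ by $H+N^{-10}W$. This preserves (C1), and it is harmless because most gaps of the new matrix exceed $N^{-4}$ (Lemma 4.3). Now $H=A+B$, where $A$ and $B$ are independent and take values in the complementary coordinate subspaces $\mathcal A$ and $\mathcal B$. By (2.2), both have entropy $o(N^2L)$ in absolute value.

Second, each of $A,B$ has entropy $o(N^2L)$ relative to a Gaussian of variance $N^{o(1)}$. By Markov's inequality we may condition each of them on an event of high probability and assume that
$$\text{the densities of $A,B$ are at most }N^{o(N^2)},\qquad |A|,|B|\le N^{1+o(1)}.\tag{2.3}$$

### 2.1 Outline of the proof

*Step 1.* We write $B=B_0+\varepsilon S$, where $\varepsilon$ is somewhat larger than the level spacing and $S$ is conditionally concentrated (Section 3). Given $B_0$, the eigenvectors of $H_0=A+B_0$ are independent of $S$ and have nearly maximal entropy (Section 4).

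*Step 2.* Let $V$ consist of $n$ consecutive eigenvectors of $H_0$, where $n$ is a small power of $N$. We show that $V^*SV$ is conditionally almost Gaussian. After a negligible perturbation, it contains a GUE matrix on a subspace of almost full dimension (Section 5). The other blocks of $S$ can be replaced by an independent copy (Section 6).

*Step 3.* It remains to study an arbitrary matrix plus a GUE block. By interlacing, its spectrum near most energies is at least as dense as a sine process. A count of the eigenvalues shows that the two agree (Section 7).

## 3 Decomposition into tame measures

**Definition 3.1.** A centered random vector $Y$ with covariance $\Sigma$ is *tame* if
$$\mathbb Ee^{\langle v,Y\rangle}\le e^{|v|^2/2},\qquad \mathbb Ee^{\langle Y,TY\rangle-\operatorname{tr}\Sigma T}\le e^{4|T|^2}$$
for all vectors $v$ and all symmetric $T$ with $\|T\|\le1/4$.

For tame $Y$ we have $\Sigma\le1$, and the $L^k$ norm of $\langle Y,TY\rangle-\operatorname{tr}\Sigma T$ is at most $Ck|T|$.

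**Lemma 3.2.** *Let $X\in\mathbb R^d$, $\mathbb E|X|^2\le ds^2$ and $0<\varepsilon\le s$. There are a random variable $\omega$ and a vector $X_0=X_0(\omega)$ such that $(X-X_0)/\varepsilon$ is tame given $\omega$, and $\mathcal I(X;\omega)\le d\log(Cs/\varepsilon)$.*

*Proof.* By scaling, let $\varepsilon=1$. For $\omega=(X_0,P)$ with $P$ positive definite, put
$$k(x;\omega)=\det P\,\exp\big(-\tfrac12\langle x-X_0,P(x-X_0)\rangle-\tfrac12\operatorname{tr}P\big).$$
This function is at most $C^d$ and vanishes as $\omega$ leaves compact sets. So there is a subprobability measure $\pi$ that maximizes $\mathbb E\log f(X)$, where $f=\int k(\cdot;\omega)\pi(d\omega)$. The choice $P=1$, $X_0\sim N(0,s^2-1)$ shows that the maximum is at least $-d\log s-d$.

Varying $\pi$ towards a point mass gives $\mathbb E[k(X;\omega')/f(X)]\le1$ for every $\omega'$. Integrating against $\pi$ shows that equality holds $\pi$-almost everywhere. Given $X$, draw $\omega$ from $k(X;\omega)\pi(d\omega)/f(X)$. Then $\omega$ has law $\pi$, and $\mathcal I(X;\omega)=\mathbb E\log(k/f)\le d\log(Cs)$. Moreover, almost surely,
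$$\mathbb E\big[k(X;\omega')/k(X;\omega)\mid\omega\big]\le1\qquad\text{for all }\omega'.$$

Let $Y=X-X_0$. Take $\omega'=(X_0+P^{-1}v,P)$ and $\omega'=(X_0,P-2T)$. Conditionally on $\omega$, we obtain
$$\mathbb Ee^{\langle v,Y\rangle}\le e^{\langle v,P^{-1}v\rangle/2},\qquad \mathbb Ee^{\langle Y,TY\rangle}\le\det(1-2P^{-1}T)^{-1}e^{-\operatorname{tr}T}.$$
The first bound gives $\mathbb EY=0$ and $\Sigma\le P^{-1}$. The second, to first order in $\pm T$, gives $\Sigma=2P^{-1}-1$. Hence $P^{-1}\le1$. Both required bounds follow, using $-\log(1-x)\le x+x^2$ for $|x|\le1/2$. ∎

## 4 Entropy of the eigenvectors

Fix a small $\eta>0$. Call a row *poor* for a group if at most $\eta N$ of its off-diagonal entries belong to that group. Suppose $p$ rows are poor for one group and $q$ for the other. Counting the entries between these rows gives $pq\le\eta N(p+q)$. So one group has at most $2\eta N$ poor rows, and we name it $A$.

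By considering a random ordering, we can order the rows so that the following holds. There is a set $\mathcal R$ of at least $(1-4\eta)N$ rows, and each $i\in\mathcal R$ has a set $\mathcal N_i$ of $p=\eta^2N/2$ *later* indices $j$ for which the entry $(i,j)$ belongs to $A$.

Let $\sigma=N^{-1/10}$. Let $\omega$ be such that $(B,\omega)$ is independent of $A$, and let $B_0=B_0(\omega)$ satisfy $\mathbb E|B-B_0|^2\le\sigma^2N^2$. For a set $J$ of indices, let the columns of $V_J$ be the corresponding orthonormal eigenvectors of $H_0=A+B_0$. Put
$$X_J=\sqrt N\,V_J+\sigma Z_J,$$
where the $Z_J\sim\gamma$ are independent of everything else.

**Proposition 4.1.** *For disjoint deterministic sets $J$ of size at most $\sqrt N$,*
$$\sum_J\mathbb E\,D(X_J\mid\omega)\le C\eta N^2L+o(N^2L).$$

We need an elementary bound. If $Z\sim\gamma$ is $p\times r$ with $r\le p/4$, and $Y$ is fixed, then
$$\mathbb E\det\big((Z+Y)^*(Z+Y)/p\big)^{-p/2}\le e^{Cpr}.\tag{4.1}$$
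Indeed, the determinant is the product of the normalized squared distances of the columns to the span of the preceding ones. Conditionally, each distance dominates the norm of a standard Gaussian in $\mathbb C^{3p/4}$.

*Proof of Proposition 4.1.* Combine the sets $J$ into $O(\eta^{-3})$ collections of $r\le\eta^3N$ indices. Relative entropy with respect to a product measure is superadditive. So it suffices to show that
$$\mathbb ED(X\mid\omega)\le C\eta NrL+o(N^2L)\tag{4.2}$$
for the $N\times r$ matrix $X=\sqrt NV+\sigma Z$ of one collection. Let $\Lambda$ be the diagonal matrix of its eigenvalues. Then $H_0X-X\Lambda=\sigma(H_0Z-Z\Lambda)$, and therefore
$$\mathbb E|H_0X-X\Lambda|^2+\mathbb E|HX-X\Lambda|^2\le\sigma^2N^{3+o(1)}.\tag{4.3}$$

*Unconditional entropy.* Let $P$ project onto the columns of $X$. The singular values of $X$ exceed $\sqrt N/2$ except with probability $e^{-N}$. So (4.3) gives $\mathbb E|(1-P)HP|^2\le\sigma^2N^{2+o(1)}$. This block of $H$ has real dimension $2r(N-r)$. By (2.2) and (2.3),
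$$\mathcal I(H;X)\ge2r(N-r)\log(1/\sigma)-o(N^2L).$$
Since $h(X)\ge\mathcal I(H;X)+h(\sigma Z)$, we get $D(X)\le r^2L+o(N^2L)$.

The same bound holds for the submatrix $X^{(i)}$ formed by the rows in $\mathcal N_i$. By (2.1) and (4.1),
$$\mathbb E\log\det(X^{(i)*}X^{(i)})\ge rL-2r^2L/p-o(NL).\tag{4.4}$$

*Conditional entropy.* Consider the linear map $T$ on $\mathcal A$ that sends $A$ to the rows of $AX$ indexed by $\mathcal R$. Restricted to the entries $A_{ij}$ with $i\in\mathcal R$, $j\in\mathcal N_i$, it is block triangular, with diagonal blocks given by the $X^{(i)}$. Hence
$$\tfrac12\log\det TT^*\ge\sum_{i\in\mathcal R}\log\det(X^{(i)*}X^{(i)})-CNr.$$

Let $\hat\Lambda$ be $\Lambda$ rounded to precision $N^{-1}$. Its entropy is $O(NL)$. By (4.3), $TA$ is determined by $(X,\omega,\hat\Lambda)$ up to mean square error $\sigma^2N^{3+o(1)}$. Apply (2.2) to this error and to the component of $A$ in $\ker T$. With (4.4),
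$$h(A\mid X,\omega,\hat\Lambda)\le2|\mathcal R|r\log(\sigma\sqrt N)-\tfrac12\mathbb E\log\det TT^*+o(N^2L)\le2|\mathcal R|r\log\sigma+C\eta NrL+o(N^2L).$$
As $A$ is independent of $\omega$, it follows that
$$\mathcal I(A;X\mid\omega)\ge2Nr\log(1/\sigma)-C\eta NrL-o(N^2L).$$
Now (4.2) follows from $h(X\mid\omega)=\mathcal I(A;X\mid\omega)+h(\sigma Z)$. ∎

We exploit this entropy through the following estimate, proved in Appendix A.

**Lemma 4.2.** *There are $c_1\in(0,1)$ and $t_0>0$, depending only on $c_0$, with the following property. Let $\mathcal E$ be a real subspace of Hermitian matrices of dimension at least $c_0N^2/2$. Let $t\le t_0$, $k\le n\le\sqrt N$ and $X_0\in\mathbb C^{N\times n}$. If a Hermitian $n\times n$ matrix $M$ has $k$ eigenvalues with moduli in $[1,t^{-c_1}]$, then*
$$\gamma\big\{X:\ |P_{\mathcal E}((X-X_0)M(X-X_0)^*)|\le tN\sqrt k\big\}\le t^{c_1Nk}.$$

### 4.1 Lower bound on the gaps

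**Lemma 4.3.** *The expected number of $i$ with $\lambda_{i+1}-\lambda_i\le N^{-4}$ is $o(N)$.*

*Proof.* Suppose not. Then, along a subsequence, the gap is this small with probability at least $4\theta>0$ when $i$ is uniform among the indices of one parity. Apply Proposition 4.1 with $\omega=B_0=B$ and $J=\{i,i+1\}$. By Markov's inequality, there is a set of values of $B$, of probability at least $\theta$, on which two things hold. The conditional probability of a small gap is at least $2\theta$, and the average of $D(X_J\mid B)$ is at most $C\eta NL/\theta$.

The gradient of the gap with respect to $B$ is $\xi=P_{\mathcal B}(V_JMV_J^*)$, where $M=\operatorname{diag}(-1,1)$. Let $p=\frac12\dim\mathcal B$, and let $\mathcal E_0\subset\mathcal B$ be any subspace of dimension less than $p$. Use Lemma 4.2 with $\mathcal E=\mathcal B\ominus\mathcal E_0$ and $t=N^{-1/20}\gg\sigma$, together with (2.1). For $B$ as above,
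$$\mathbb P(\operatorname{dist}(\xi,\mathcal E_0)\le N^{-1}\mid B)\le C\eta/\theta+o(1)\le\theta,$$
if $\eta$ is small enough.

Draw $p$ independent copies $(A_j,i_j)$. With probability at least $\theta^{p+1}$, all $p$ gaps $g_j(B)$ of $A_j+B$ are small, the spectra are simple, and each gradient is at distance at least $N^{-1}$ from the span of the preceding ones. Fix the $(A_j,i_j)$ so that the set $\mathcal S$ of such $B$ has at least this probability. By (2.3), the volume of $\mathcal S$ is at least $N^{-o(N^2)}$.

On $\mathcal S$, the Cauchy–Binet formula shows that some $p\times p$ minor of the Jacobian of $(g_j)$ is at least $2^{-N^2}N^{-p}$. There are at most $2^{N^2}$ minors. Fix one, and fix the remaining coordinates of $B$. These range over a ball of volume $N^{o(N^2)}$.

A regular preimage of a value $(g_j)$ gives a nondegenerate solution of the system
$$\det(A_j+B-x_j)=\det(A_j+B-x_j-g_j)=0,\qquad j\le p.$$
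These are $2p$ equations of degree at most $N$ in $2p$ unknowns. By Bézout's theorem there are at most $N^{2p}$ regular preimages. The area formula now bounds the volume of $\mathcal S$ by $N^{o(N^2)}N^pN^{-4p}N^{2p}$. This is a contradiction, since $p\ge c_0N^2/2$. ∎

## 5 Creation of a Gaussian block

### 5.1 A central limit theorem

**Proposition 5.1.** *Let $S$ be tame in a space of dimension at most $N^2$, with covariance $\Sigma$. Let $\zeta$ be a discrete function of $S$ with entropy at most $N^{3/2}$. Let $\alpha$ be independent of $S$, and let $P=P_\alpha$ be a linear map into $\mathbb R^d$, where $d\le N^{1/20}$. Suppose that*
$$\|P\|\le C,\qquad(\mathbb E|PQ|^k)^{1/k}\le Ck\sqrt d\,|Q|/N\quad\text{for all $Q$ and }k\ge1.\tag{5.1}$$
*Then the expected $1$-Wasserstein distance between the law of $PS$ given $(\alpha,\zeta)$ and $N(0,P\Sigma P^*)$ is at most $Cd^5N^{-1/24}$.*

*Proof.* Let $\kappa=N^{1/24}$, and let $f_{\alpha,\zeta}$ be $1$-Lipschitz. At the cost $C\sqrt d/\kappa$, we convolve $f$ with a probability density whose Fourier transform is supported in $[-\kappa,\kappa]^d$. We then interpolate along $\sqrt s\,PS+\sqrt{1-s}\,\Gamma$, with $\Gamma\sim N(0,P\Sigma P^*)$, and integrate by parts in $\Gamma$. This reduces the claim to a bound on
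$$\mathbb E\big[\langle S,\Phi_\zeta(S)\rangle-\operatorname{tr}\Sigma\nabla\Phi_\zeta(S)\big],\qquad\Phi_\zeta(x)=\mathbb E_\alpha P^*F_{\alpha,\zeta}(Px),\tag{5.2}$$
where $|F|\le1$ and $F$ has Fourier support in the same cube. We drop the index $\zeta$.

Bernstein's inequality gives $|\nabla^kF|^2\le(d\kappa^2)^k$. If $P'$ is an independent copy of $P$, then (5.1) gives
$$|\nabla^k\Phi|^2\le(d\kappa^2)^k\,\mathbb E\|PP'^*\|^{k+1}\le(d\kappa^2)^k\big(C(k+1)d^{3/2}/N\big)^{k+1}.$$
With $\beta=Cd^3\kappa^2$, this and (5.1) imply, at every point,
$$|\Phi|\le\beta/N,\qquad\|\nabla\Phi\|\le\beta/N^2,\qquad|\nabla^k\Phi|^2\le k!\,(\beta/N)^{k+1}.\tag{5.3}$$

The idea is that $\Phi(S)$ can be recovered from a very noisy observation of $S$. Let $u=N^{1/6}$. Since $\Phi$ is entire of exponential type, we may define $\Phi^\sharp(y)=\mathbb E\Phi(y+iuW')$. Then
$$\Phi^\sharp(x+uW)=\sum_{k\ge0}\frac{u^k}{k!}\nabla^k\Phi(x)\big[{:}W^{\otimes k}{:}\big]$$
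is the orthogonal Hermite expansion in $W$. Let $Y_j=S+uW_j$, $j=1,2$, with independent noises. By (5.3), both
$$\Phi^\sharp(Y_2)-\Phi(S)-u\nabla\Phi(S)W_2\qquad\text{and}\qquad u\big(\nabla\Phi^\sharp(Y_1)-\nabla\Phi(S)\big)$$
have $L^2$ norm at most $Cu^2(\beta/N)^{3/2}$.

Let $T$ be the point nearest to $\nabla\Phi^\sharp(Y_1)$ in the convex set $\{|T|\le\beta/N,\ \|T\|\le\beta/N^2\}$, which contains $\nabla\Phi(S)$. Let $b=\Phi^\sharp(Y_2)-TY_2$. Since $W_2$ is independent of $(S,T)$,
$$\Phi(S)=TS+b+e,\qquad\|e\|_{L^2}+u\|T-\nabla\Phi(S)\|_{L^2}\le Cu^2(\beta/N)^{3/2},\qquad\|b\|_{L^2}\le C\beta/N.$$

The pair $(T,b)$ is a function of $(\zeta,Y_1,Y_2)$. Its mutual information with $S$ is therefore at most $\mathcal I=2N^2/u^2$. Apply (2.1) to the joint law and the product of the marginals, and use tameness. This gives
$$|\mathbb E\langle S,b\rangle|\le\sqrt{2\mathcal I}\,\|b\|_{L^2}\le C\beta/u,$$
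and, with $v=N^2/(4\beta u)$,
$$|\mathbb E[\langle S,TS\rangle-\operatorname{tr}\Sigma T]|\le\mathcal I/v+4v\beta^2/N^2\le C\beta/u.$$
The remaining terms of (5.2) are at most $CNu^2(\beta/N)^{3/2}\le Cd^5N^{-1/24}$. ∎

### 5.2 The covariance of the block

From now on we use the parameters
$$\mu=N^{1/10000},\quad n=\mu^{14},\quad t=\mu^{-1/8},\quad\tau=t^3,\quad a=t^{c_1/2},\quad m=a^{-1/2}.\tag{5.4}$$
All of $\mu,n,1/t,1/a,m$ are fixed positive powers of $N$, and $m\le\mu$.

Given $\varepsilon\le\sigma$, Lemma 3.2 gives $B=B_0+\varepsilon S$ with $S\in\mathcal B$ tame given $\omega$. Let $\Sigma$ be its conditional covariance. The information bound and (2.3) give $h(S\mid\omega)\ge-o(N^2L)$, so $\mathbb E\log\det\Sigma\ge-o(N^2L)$. Since $\Sigma\le1$, the spectral subspace $\mathcal E=\{\Sigma\ge t^2\}$ has dimension at least $c_0N^2/2$ with high probability.

Divide the indices into blocks $J$ of $n$ consecutive ones, discarding fewer than $n$. Write $V=V_J$.

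**Proposition 5.2.** *Fix $\theta>0$. On an enlarged probability space there are an $n\times n$ Hermitian matrix $Q$, an orthogonal projection $\Pi$ on $\mathbb C^n$, and GUE matrices $W,W'$ with these properties. The matrix $W'$ is independent of $(\omega,A,S)$, and $W$ is independent of $(\omega,A,Q,\Pi)$. Outside an event of probability $p_J$,*
$$\big|V^*SV+a\tau W'-Q-\tfrac\tau2\Pi W\Pi\big|\le N^{-1/50},\qquad\operatorname{rank}\Pi\ge(1-16\theta)n.$$
*The average of $p_J$ over $J$ is at most $C\eta/\theta+o(1)$.*

*Proof.* Condition on $\omega$. Apply Lemma 3.2 at scale one to $X=X_J$. We get $X=X_0+Y$, with $Y$ tame given a label $\omega'$ and $\mathcal I(X;\omega')\le CNn$. Condition also on $\omega'$. Then $\alpha=(A,Z_J)$ is still independent of $S$. With high probability, $|X_0|\le N$ and $\|Y\|\le C\sqrt N$.

*Gaussian approximation.* Put $\psi(M)=YMY^*/N$ for Hermitian $n\times n$ matrices $M$. Tameness gives $|\mathbb E\psi(M)|\le C\sqrt{n/N}\,|M|$. Define $P$ by $P^*M=P_{\mathcal B}(\psi(M)-\mathbb E\psi(M))$ if $\|Y\|\le C\sqrt N$, and $P=0$ otherwise. The moment bound for quadratic forms in $Y$ gives (5.1) with $d=n^2$.

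Let $\zeta$ be $SX_0$ rounded to precision $N^{-2}$. Its entropy is $O(NnL)$. The difference $X^*SX-Y^*SY$ depends on $S$ only through $SX_0$, and $X/\sqrt N$ differs from $V$ by $\sigma Z_J/\sqrt N$. Hence, with high probability,
$$V^*SV=PS+Q_0(\alpha,\zeta)+O(N^{-1/20}).$$
By Proposition 5.1, we can couple $PS$ to a matrix $\Gamma$ whose law given $(\alpha,\zeta)$ is $N(0,\mathcal C)$, where $\mathcal C=P\Sigma P^*$. With high probability, $|PS-\Gamma|=o(N^{-1/50})$.

*Directions of small variance have low rank.* Fix a $t$-net of the ball $|M|\le4\sqrt n/a$. Let $\mathcal S$ be the set of $X$ for which some $M$ in the net has $\theta n$ eigenvalues with moduli in $[1,t^{-c_1}]$ and satisfies $|P_{\mathcal E}\psi(M)|\le t\sqrt{\theta n}$. By Lemma 4.2,
$$\gamma(\mathcal S)\le N^{Cn^2}t^{c_1\theta nN}\le t^{c_1\theta nN/2}.$$
By (2.1) and Proposition 4.1, the probability of $X\in\mathcal S$, averaged over $J$, is at most $C\eta/\theta+o(1)$. Assume that $X\notin\mathcal S$ and $\|Y\|\le C\sqrt N$.

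Define $q(M)=a^2|M|^2+\tau^{-2}\langle M,\mathcal CM\rangle$. We claim that
$$q(M)\le16n\quad\Longrightarrow\quad M\text{ has fewer than $3\theta n$ eigenvalues of modulus above }2.\tag{5.5}$$
Indeed, such an $M$ lies in the above ball, and at most $\theta n$ of its eigenvalues exceed $4/(a\sqrt\theta)=o(t^{-c_1})$ in modulus. Moreover,
$$|P_{\mathcal E}\psi(M)|\le t^{-1}\langle M,\mathcal CM\rangle^{1/2}+|\mathbb E\psi(M)|\le5t^2\sqrt n.$$
If (5.5) failed, the nearest point of the net would show that $X\in\mathcal S$.

*Choice of the subspace.* Extend $q$ to a Hermitian form on all complex matrices by $q(M_1+iM_2)=q(M_1)+q(M_2)$. Let $M_0$ maximize
$$\log\det(1+MM^*)-q(M).$$
Stationarity under dilation gives $q(M_0)=\operatorname{tr}M_0M_0^*(1+M_0M_0^*)^{-1}\le n$. Write $M_0=M_1+iM_2$ and apply (5.5) to $4M_1$ and $4M_2$. It follows that $M_0$ has at most $8\theta n$ singular values above $1$.

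Let $\Pi$ project onto the orthogonal complement of the corresponding left and right singular vectors. Its corank is at most $16\theta n$. At the maximum, the Laplacian along each complex line $M_0+zM$ is nonpositive. Therefore
$$q(M)\ge\operatorname{tr}\big[(1+M_0M_0^*)^{-1}M(1+M_0^*M_0)^{-1}M^*\big]\ge\tfrac14|\Pi M\Pi|^2.$$
So the covariance $\tau^2q$ of $\Gamma+a\tau W'$ dominates that of $\frac\tau2\Pi W\Pi$. Given $(\alpha,\zeta)$, we can thus write $\Gamma+a\tau W'=\Gamma_0+\frac\tau2\Pi W\Pi$ with $\Gamma_0$ and $W$ independent. Take $Q=Q_0+\Gamma_0$, and set $\Pi=0$ in the excluded cases. ∎

## 6 Cutoff estimates

For a Hermitian matrix $Y$, define the smoothed counting function
$$\Theta_i^Y(r)=\sum_j\frac r{|\lambda_j(Y)-\lambda_i(Y)|+r}.$$
It increases with $r$, while $\Theta_i^Y(r)/r$ decreases.

Call a random Hermitian matrix $X$ *$\varepsilon$-subgaussian* if $\mathbb Ee^{\langle M,X\rangle}\le e^{\varepsilon^2|M|^2/2}$ for all $M$. For such $X$ and deterministic $R\ge0$, with probability $1-N^{-20}$,
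$$\|RXR\|\le C\varepsilon L^3\,|R|\,\|R\|.\tag{6.1}$$
To see this, group the eigenvalues of $R$ dyadically by their rank. Those in the $j$-th group are at most $2^{-j/2}|R|$. By a net argument, the $(j,j')$ block of $X$, for $j\ge j'$, has norm at most $C\varepsilon(2^{j/2}+L)$. Summing over the $O(L^2)$ blocks gives (6.1).

**Lemma 6.1.** *Let $Y$ be deterministic, let $X$ be $\varepsilon$-subgaussian, and let $r>0$. With probability $1-N^{-10}$ the following holds for every $i$. Let $\Theta$ be either $\Theta_i^Y(r)$ or $\Theta_i^{Y+X}(r)$, and suppose that $\delta:=\varepsilon L^4\sqrt\Theta/r\le1/100$. Then $R=(|Y-\lambda_i(Y)|+r)^{-1/2}$ satisfies $\|RXR\|\le\delta$.*

*Moreover, for any Hermitian $X$, the bound $\|RXR\|\le\delta\le1/10$ implies:*

1. *$|\lambda_j(Y+X)-\lambda_j(Y)|\le\delta(|\lambda_j(Y)-\lambda_i(Y)|+r)$ for all $j$. In particular, $\Theta_i^Y(r)$ and $\Theta_i^{Y+X}(r)$ agree within a factor $2$.*
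2. *A unit eigenvector $u$ of $Y+X$ with eigenvalue within $2r$ of $\lambda_i(Y)$ satisfies $|R^{-1}u|^2\le Cr$.*

*Proof.* Statement 1 follows from $\pm X\le\delta R^{-2}$ and the min-max principle.

For statement 2, let $\lambda$ be the eigenvalue and $v=R^{-1}u$. Then $R(Y-\lambda)Rv=-RXRv$. On the spectral subspace $|Y-\lambda_i(Y)|\ge5r$, the operator on the left has modulus at least $1/2$. So the component of $v$ there has norm at most $|v|/5$. The other component has squared norm at most $6r$.

For the main claim, let $r_i$ solve $\varepsilon L^4\sqrt{\Theta_i^Y(r_i)}/r_i=1/10$. Apply (6.1) at the deterministic scale $\max(r,r_i)$. By statement 1, the two counting functions agree within a factor $2$ at this scale. If $r_i>r$, monotonicity would give $\delta\ge1/(10\sqrt2)$, a contradiction. So the scale is $r$, and (6.1) is the claimed bound. ∎

Return to the setting of Section 5.2, and put
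$$\varepsilon'=\varepsilon\tau/2,\qquad\ell=\varepsilon'm^{0.51},\qquad r=\mu\ell.$$
By (5.4), $\varepsilon\sqrt{\mu m}/r\le2t$. Call $i\in J$ *interior* if it is at least $\mu^{13}$ away from the ends of $J$ and $\Theta_i^{H_0}(r)\le2\mu m$. For such $i$,
$$|\lambda_j(H_0)-\lambda_i(H_0)|\ge\mu^{10}r\qquad\text{for all }j\notin J.\tag{6.2}$$
Let $\tilde S$ be a copy of $S$ that, given $\omega$, is independent of all other variables. With $P=VV^*$, set
$$\tilde H=H_0+\varepsilon(PSP+\tilde S-P\tilde SP).$$

**Lemma 6.2.** *Condition on $(\omega,A)$ and let $i$ be interior. With high probability, uniformly in the conditioning and in $i$, we have $|\lambda_j(\tilde H)-\lambda_j(H)|\le\varepsilon'\mu^{-3/2}$ for all $j$ with $|\lambda_j(H_0)-\lambda_i(H_0)|\le r$.*

*Proof.* Interpolate by replacing $\tilde S$ with $S_\varphi=S\cos\varphi+\tilde S\sin\varphi$, and write $\dot S=\partial_\varphi S_\varphi$. Let $E=\lambda_i(H_0)$ and $R=(|H_0-E|+r)^{-1/2}$. The subscripts $\parallel$ and $\perp$ refer to $P$ and $1-P$.

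By (6.1) and (6.2), with high probability and for all $\varphi$, both $S_\varphi$ and $\dot S$ satisfy
$$\varepsilon\|R\,\cdot\,R\|=o(1),\qquad\varepsilon\|R_\perp\cdot R_\perp\|\le\mu^{-5}.$$
Let $(\lambda,u)$ be the $j$-th eigenpair along the path, and let $v=R^{-1}u$. By Lemma 6.1, $|\lambda-E|\le2r$ and $|v|^2\le Cr$.

On the range of $1-P$ we have $R(H_0-\lambda)R=\operatorname{sgn}(H_0-E)+O(\mu^{-10})$. So the eigenvalue equation gives
$$v_\perp=-\varepsilon\operatorname{sgn}(H_0-E)R_\perp S_\varphi R_\parallel v_\parallel+O(\mu^{-5}|v|).$$
With $G=R_\perp\operatorname{sgn}(H_0-E)R_\perp$, first order perturbation theory yields, for almost every $\varphi$,
$$\dot\lambda=-\varepsilon^2\big\langle v_\parallel,R_\parallel(\dot SGS_\varphi+S_\varphi G\dot S)R_\parallel v_\parallel\big\rangle+O(\mu^{-5}r).$$

The middle factor equals
$$\sin2\varphi\,(\tilde SG\tilde S-SGS)+\cos2\varphi\,(SG\tilde S+\tilde SGS).$$
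In the eigenbasis of $H_0$, the entries of both brackets that are indexed by $J$ are centered. By tameness, their variances are at most $C|G|^2$.

With $\Theta=\Theta_i^{H_0}(r)\le2\mu^2$, we have $|R|^2=\Theta/r$ and $|G|^2\le\Theta\mu^{-10}r^{-2}$. Hence each bracket, conjugated by $\varepsilon R_\parallel$, has Hilbert–Schmidt norm at most
$$C\varepsilon^2|R|^2|G|\le C\sqrt\Theta\,\mu^{-5}\le C\mu^{-4}$$
in $L^2$. So with high probability $|\dot\lambda|\le C\mu^{-7/2}r=o(\varepsilon'\mu^{-3/2})$. ∎

## 7 Sine kernel for a Gaussian block

In this section we use units in which $\varepsilon'=1$, so $\ell=m^{0.51}$. The following lemma is proved in Appendix B.

**Lemma 7.1.** *Let $Y$ be a deterministic Hermitian matrix of size at most $b^C$, and let $E\in\mathbb R$. Suppose that $z_*=x_*+ib$ satisfies*
$$z_*=E+\operatorname{tr}(Y-z_*)^{-1},\qquad\operatorname{Re}\big[1-\operatorname{tr}(Y-z_*)^{-2}\big]\ge b^{-1/10}.$$
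*As $b\to\infty$, the eigenvalues of $\frac b\pi(Y+W-E)$ converge to the sine process, uniformly in $Y$ and $E$.*

Let $0\le O\le1$ be continuous. Put $O_i^\sharp=O_i$ if $m^{-2/3}\le\lambda_{i+k}-\lambda_i\le1$, and $O_i^\sharp=1$ otherwise.

**Proposition 7.2.** *Let $K$ be a deterministic $N\times N$ Hermitian matrix with eigenpairs $(\lambda_j,u_j)$, and let $\Pi$ be an orthogonal projection. Let $\mathcal J$ be a set of indices $i$ with*
$$\Theta_i^K(\ell)\le4m,\qquad\#\{j:|\lambda_j-\lambda_i|\le\ell\}\ge m^{0.999}.\tag{7.1}$$
*Let $\mathcal J^+$ be the set of $j$ with $|\lambda_j-\lambda_i|\le2\ell$ for some $i\in\mathcal J$. For every $\delta>0$ and all large $N$,*
$$\mathbb E\sum_{i\in\mathcal J}O_i^\sharp(K+\Pi W\Pi)\le(\langle O\rangle+\delta)|\mathcal J^+|+C_\delta\sum_{j\in\mathcal J^+}|(1-\Pi)u_j|^2,$$
*where $C_\delta$ depends only on $\delta$ and $O$.*

*Proof.* Divide $\mathbb R$ into intervals of length $\ell$, and keep those that contain some $\lambda_i$ with $i\in\mathcal J$. By (7.1), at most $3|\mathcal J^+|m^{-0.999}$ intervals are kept. Let $w=\ell m^{-0.0025}$. For a kept interval $I$, put $\mathcal J_I=\{j:\lambda_j\in I\}$ and
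$$\mathfrak d=\sum_{j\in\mathcal J_I}|(1-\Pi)u_j|^2+\#\{j:\operatorname{dist}(\lambda_j,\partial I)\le2w\}.$$
For a suitable shift of the grid, the second terms sum to $o(|\mathcal J^+|)$. So it suffices to prove
$$\mathbb E\sum_{i\in\mathcal J_I}O_i^\sharp\le(\langle O\rangle+4\delta)|\mathcal J_I|+C_\delta(\mathfrak d+m^{0.998}).\tag{7.2}$$

*The self-consistent density.* On the range of $\Pi$, let $G_0(z)=\Pi(K-z)^{-1}\Pi$ and $\mathfrak m_0=\operatorname{tr}G_0$. By [HRS], the equation
$$\mathfrak m=\operatorname{tr}G,\qquad G=(G_0^{-1}-\mathfrak m)^{-1}$$
has a solution on the upper half-plane that is the Stieltjes transform of a measure $\nu$ of mass $\operatorname{rank}\Pi$. Taking imaginary parts gives $|G|\le1$. Thus $\mathfrak m$ is bounded, and $\nu$ has the density $\rho=b/\pi$, where $b=\operatorname{Im}\mathfrak m(E+i0)$. We also have $G-G_0=\mathfrak mGG_0$, so $|\mathfrak m-\mathfrak m_0|\le|\mathfrak m||G_0|$.

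Let $z_0$ be the point at height $\ell$ above the center of $I$. There (7.1) gives $|G_0|=o(1)$ and $|\mathfrak m|\le2|\mathfrak m_0|\le Cm/\ell$. Since $\|G\|\le1/\ell$, also $|G(z_0)|=o(1)$.

At height $y=m^{0.505}$ above $I$, (7.1) gives $|G_0|\le Cm^{-0.005}$ and $\int_I|\mathfrak m_0|\le Cm\log m$. Hence $\int_I|\mathfrak m-\mathfrak m_0|\le Cm^{0.996}$ at this height.

Integrate the imaginary parts over $I$ with a length $w$ removed at each end. The part of $\nu$ outside $I$ contributes at most $C(y/w)\ell\operatorname{Im}\mathfrak m(z_0)\le Cm^{0.9975}$. The integral of $\pi^{-1}\operatorname{Im}\mathfrak m_0$ is at least $(1-Cy/w)(|\mathcal J_I|-\mathfrak d)$. Therefore
$$\nu(I)\ge|\mathcal J_I|-\mathfrak d-Cm^{0.998}.\tag{7.3}$$

*Good energies.* For almost every real $E$ we can write $G_0(E)=(Y-E)^{-1}$, where $Y=Y(E)$ is the Hermitian Schur complement. If $b>0$, then $z_*=E+\mathfrak m(E)$ solves the equation of Lemma 7.1, and the eigenvalues $y_j$ of $Y$ satisfy $\sum|y_j-z_*|^{-2}=1$.

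By Cauchy interlacing for the compression $G_0(E)$, the $j$-th eigenvalue of $Y$ on either side of $E$ is at least as far from $E$ as that of $K$. For $E\in I$, split the sum $\mathfrak m=\sum(y_j-z_*)^{-1}$ at $|y_j-E|=2|\mathfrak m|+\ell$, and use Cauchy–Schwarz on the near part. By (7.1),
$$|\mathfrak m|\le C\sqrt{m(1+|\mathfrak m|/\ell)}+Cm/\ell,\qquad\text{so}\qquad b\le C\sqrt m.$$

The analytic function $q=1-\operatorname{tr}G^2$ satisfies $|q-1|\le1$ and $q(z_0)=1+o(1)$. For $s=m^{-0.02}$, the function $\operatorname{Re}\frac s{s+q}$ is harmonic, bounded and nonnegative. It is at most $2s$ at $z_0$, and at least $1/4$ where $|q|\le s$. By the Poisson formula, the set $\{E\in I:|q|\le s\}$ has length at most $Cs\ell$. Let
$$\mathcal G=\{E\in I:\ b\ge m^{0.48},\ |q|\ge s\}.$$
Then $\nu(I\setminus\mathcal G)\le Cm^{0.99}$, so (7.3) also holds for $\nu(\mathcal G)$. On $\mathcal G$ we have $\operatorname{Re}q\ge|q|^2/2\ge b^{-1/10}$, and Lemma 7.1 applies.

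*Domination and counting.* Let $\hat H=K+\Pi W\Pi$ and $E\in\mathcal G$. Let $\mathbf d=(d_j^\pm)_{j\le k}$ be the distances from $E$ to the $j$-th eigenvalue of $\hat H$ on the right and on the left, multiplied by $\rho(E)$. Define $\mathbf d'$ in the same way for $Y(E)+W$. Since
$$\Pi(\hat H-E)^{-1}\Pi=(Y(E)+W-E)^{-1},$$
interlacing gives $\mathbf d\le\mathbf d'$ in every coordinate. Set
$$\varrho(\mathbf d)=\sum_{j=1}^k\frac1{d_j^++d^-_{k+1-j}}.$$
Each term corresponds to $k+1$ consecutive points surrounding $E$. Define $\varrho^O$ and $\varrho^\sharp$ by multiplying each term by $1-O$ and $1-O^\sharp$, respectively, evaluated at these points. For the sine process, Campbell's formula gives $\mathbb E\varrho=1$ and $\mathbb E\varrho^O=1-\langle O\rangle$.

Let $\mathcal J'$ consist of the indices of the eigenvalues of $\hat H$ in $I$ and the $k$ preceding indices. Then
$$\int_{\mathcal G}\rho\,\varrho(\mathbf d)\,dE\le|\mathcal J'|,\qquad\int_{\mathcal G}\rho\,\varrho^\sharp(\mathbf d)\,dE\le\sum_{i\in\mathcal J'}(1-O_i^\sharp).$$
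By Lemma 6.1, eigenvalues near $I$ move by $o(w)$, so $\mathbb E|\mathcal J'\triangle\mathcal J_I|\le\mathfrak d+C$.

Choose a compact set $\mathcal D$ of configurations of distinct points, none at the origin, whose interior carries all but $\delta$ of $\mathbb E\varrho$ for the sine process. The function $\varrho$ is strictly decreasing in each coordinate. So if $\mathbf d'\in\mathcal D$ and $\varrho(\mathbf d)-\varrho(\mathbf d')$ is small, then $\mathbf d$ is close to $\mathbf d'$. In that case the spacings are of order $1/\rho$, and the cutoff in $O^\sharp$ is inactive. Hence, in all cases,
$$\varrho^\sharp(\mathbf d)\ge\mathbf 1_{\mathcal D}(\mathbf d')\big(\varrho^O(\mathbf d')-\delta\big)-C_\delta\big(\varrho(\mathbf d)-\varrho(\mathbf d')\big).$$

Take expectations, multiply by $\rho$, and integrate over $\mathcal G$. By Lemma 7.1 and Fatou's lemma,
$$\mathbb E\sum_{i\in\mathcal J'}(1-O_i^\sharp)\ge(1-\langle O\rangle-3\delta)\nu(\mathcal G)-C_\delta\big(\mathbb E|\mathcal J'|-(1-o(1))\nu(\mathcal G)\big).$$
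Inserting the lower bound on $\nu(\mathcal G)$ gives (7.2). ∎

## 8 Proof of the Main Theorem 2.1

It suffices to find $C_*$, independent of $k$ and $O$, such that
$$\limsup_{N\to\infty}\frac1N\mathbb E\sum_iO_i\le C_*\langle O\rangle\qquad\text{for all continuous }0\le O\le1.\tag{8.1}$$
Indeed, the sine process is mixing [S], so its Palm measure is ergodic under the shift by one point. Thus the observable $\big|p^{-1}\sum_{j<p}O_{i+j}-\langle O\rangle\big|$ has small Palm mean when $p$ is large. It is a bounded function of gap ratios, continuous in the open simplex. So it has a continuous majorant with small Palm mean, and applying (8.1) to the majorant gives the theorem.

*Choice of scales.* Let $\Lambda=m^{0.0001}$. Consider the scales $\ell=N^{-5}\Lambda^q$, $q=0,1,\dots$, up to the first one that exceeds $N^{-0.45}$. Their number $C_*$ is bounded in terms of $c_0$. Say that $i$ has *type* $\ell$ if
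$$\Theta_i^H(\ell)\le m,\qquad\#\{j:|\lambda_j-\lambda_i|\le\ell/2\}\ge m^{0.999}.$$
We claim that, with high probability, all but $o(N)$ indices have a type.

For most $i$, Lemma 4.3 gives $\Theta_i^H\le2$ at the smallest scale. By (2.3), most eigenvalues lie in $[-N^{0.51},N^{0.51}]$, so for most $i$ we have $\Theta_i^H\ge m$ at the largest scale. For these $i$, some scale satisfies $m/\Lambda\le\Theta_i^H(\ell)\le m$.

Fix this $\ell$, and divide $\mathbb R$ into intervals of length $\ell/2$. Choose one such index in each interval that contains one. The sum of $\Theta_i^H(\ell)$ over the chosen indices is at most $CNL$, so there are at most $CNL\Lambda/m$ such intervals. Those with fewer than $m^{0.999}=m\Lambda^{-10}$ eigenvalues contain $o(N)$ eigenvalues in total. This proves the claim.

*One scale and one block.* Fix $\ell$, and define $\varepsilon$ by $\ell=\varepsilon'm^{0.51}$ and $\varepsilon'=\varepsilon\tau/2$. Then $\varepsilon\le\sigma$. Fix a block $J$, take $Q,\Pi,W,W'$ from Proposition 5.2, and define
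$$K=H_0+\varepsilon(VQV^*+\tilde S-P\tilde SP),\qquad\hat H=K+\varepsilon'V\Pi W\Pi V^*.$$
The matrix $W$ is independent of $(K,V,\Pi)$. Outside the event of probability $p_J$,
$$\|\hat H-\tilde H-2a\varepsilon'VW'V^*\|\le\varepsilon N^{-1/50}=o(\varepsilon'/m).\tag{8.2}$$

Let $i\in J$ have type $\ell$ and be at least $\mu^{13}$ away from the ends of $J$. Apart from the event in Proposition 5.2, each of the following statements fails with probability $o(1)$, uniformly in $i$.

1. We have $\Theta_i^H(r)\le\mu m$. So Lemma 6.1, applied to $H_0+\varepsilon S$, shows that $i$ is interior.
2. By Lemma 6.2, the eigenvalues of $H$ within $\ell$ of $\lambda_i$ move by $o(\varepsilon'/m)$ when we pass to $\tilde H$. The distant ones are controlled by Lemma 6.1 at scale $r$. Thus every $\lambda_j$ moves by $o(|\lambda_j-\lambda_i|+\ell)$.
3. The same two bounds hold when we pass to $\hat H$. This follows from (8.2) and Lemma 6.1 at scale $\ell$, since $a\sqrt m\,L^4=o(1/m)$.
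4. Hence $\Theta_i^{\hat H}(\ell)\le2m$. Lemma 6.1, applied to $K+\varepsilon'V\Pi W\Pi V^*$, shows that $i$ satisfies (7.1) for $K$.

By 2, 3 and the uniform continuity of $O$, we have $O_i(H)\le O_i^\sharp(\hat H)+o(1)$.

Let $\mathcal J$ be the set of interior indices that satisfy (7.1) for $K$. Up to the error in (8.2), $K-H_0$ is a sum of boundedly many matrices that are $O(\varepsilon)$-subgaussian given $(\omega,A,\Pi)$. By (6.1), with probability $1-p_J-o(1)$, we have $\|R(K-H_0)R\|=o(1)$ at scale $r$ for all interior indices.

On this event, Lemma 6.1 and (6.2) show that $\mathcal J^+\subset J$. They also show that $|(1-P)u_j|^2\le C\mu^{-10}$ for the eigenvectors $u_j$ of $K$ with $j\in\mathcal J^+$. If in addition $\operatorname{rank}\Pi\ge(1-16\theta)n$, then
$$\sum_{j\in\mathcal J^+}|(1-V\Pi V^*)u_j|^2\le16\theta n+o(n).$$
None of these events involves $W$. So we may condition on $(\omega,A,K,\Pi)$ and apply Proposition 7.2. This gives
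$$\mathbb E\sum_{i\in J\text{ of type }\ell}O_i(H)\le n\big(\langle O\rangle+\delta+16C_\delta\theta+Cp_J+o(1)\big).$$

*Conclusion.* Summing over blocks and scales, we obtain
$$\limsup_{N\to\infty}\frac1N\mathbb E\sum_iO_i\le C_*\big(\langle O\rangle+\delta+16C_\delta\theta+C\eta/\theta\big).$$
Let $\eta\to0$, then $\theta\to0$, and then $\delta\to0$. This proves (8.1) and the theorem. ∎

## Appendix A. Proof of Lemma 4.2

By unitary invariance, we may assume that $M$ is diagonal. Condition on all columns of $X$ except $k$ that correspond to the specified eigenvalues, and let $M_k$ be the corresponding block.

Write the remaining columns as $(X_1+X_2)/\sqrt2$, with independent $X_1,X_2\sim\gamma$. Apply Cauchy–Schwarz once in each variable and take the second difference. The fourth power of the probability is then at most
$$\mathbb P\big(|P_{\mathcal E}(ZM_kZ'^*+Z'M_kZ^*)|\le4tN\sqrt k\big),$$
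with independent $Z,Z'\sim\gamma$ of size $N\times k$. The law of $t^{c_1}ZM_k$ is at most $t^{-2c_1Nk}\gamma$. Put $T_YZ=P_{\mathcal E}(ZY^*+YZ^*)$. It suffices to prove
$$\mathbb P\big(|T_{Z'}Z|\le4tN\sqrt k\big)\le t^{cNk}\tag{A.1}$$
and then to take $c_1=c/8$.

Let $\mathcal T=N^{-1}\sum_jD_j^2$, where $(D_j)$ is an orthonormal basis of $\mathcal E$. Then $0\le\mathcal T\le1$ and $\operatorname{tr}\mathcal T\ge c_0N/2$. So the spectral subspace $F=\{\mathcal T\ge c_0/4\}$ has dimension $p\ge c_0N/4$.

Let $k'=\lceil k/2\rceil$, and let $U$ have $k'$ orthonormal columns in $F$. The map $T_U$ acts on a space of real dimension $2Nk'$, and
$$\|T_U\|\le2,\qquad|T_U|^2=4N\operatorname{tr}U^*\mathcal TU\ge c_0Nk'.$$
Hence $T_U$ has at least $2c_2Nk$ singular values above $c_2$, for some $c_2=c_2(c_0)>0$. By the singular value decomposition, it follows that
$$\text{if $Y$ has columns in $F$, then $T_Y$ has $2c_2Nk$ singular values at least }c_2\,s_{k'}(Y),\tag{A.2}$$
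where $s_{k'}(Y)$ is the $k'$-th largest singular value of $Y$.

If $T_{Z'}$ has $c_2Nk$ singular values above $\sqrt{tN}$, then the probability over $Z$ in (A.1) is at most $(C\sqrt t)^{c_2Nk}$. The event $|Z'|^2>t^{-1/2}Nk$ has probability at most $t^{Nk}$. Call the remaining values of $Z'$ *bad*.

Fix the component of $Z'$ orthogonal to $F$, and let $Y$ be the difference of two bad values with this component. By Weyl's inequality and (A.2), $s_{k'}(Y)\le C\sqrt{tN}$. Also $|Y|^2\le4t^{-1/2}Nk$. Bounding the larger singular values by the arithmetic-geometric mean inequality gives
$$\det(Y^*Y/p)\le C^kt^{k/2}t^{-k/4}.$$
Keep one of the two bad values fixed. By (4.1) and Markov's inequality, the bad values have conditional probability at most $(Ct^{1/4})^{pk/2}$. This proves (A.1). ∎

## Appendix B. Proof of Lemma 7.1

Let $y_1,\dots,y_p$ be the eigenvalues of $Y$. By [J], the eigenvalues of $Y+W$ form a determinantal process with kernel
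$$\mathcal K(x,x')=\frac1{(2\pi i)^2}\oint dz\int dw\ \frac{e^{(w-x')^2/2-(z-x)^2/2}}{w-z}\prod_j\frac{w-y_j}{z-y_j}.$$
Here $z$ encircles the $y_j$, and $w$ runs upwards on a vertical line that does not meet the $z$ contour.

Take the $z$ contour to be the boundary of $\{\sum|z-y_j|^{-2}>1\}$. Its upper half is the part of a continuous graph $z(x)=x+ib(x)$, $b(x)\geq 0$, where $b(x)>0$. This graph passes through $z_*$. Move the vertical line to $\operatorname{Re}w=x_*$.

Let $x=E+u$ and $x'=E+v$, with $|u|,|v|\le C/b$. Up to a conjugation of the kernel, the residue at $w=z$ is
$$\frac{\sin b(u-v)}{\pi(u-v)}.$$
Put $\phi(z)=\frac12(z-E)^2+\sum\log(z-y_j)$. The remaining double integral is bounded by
$$C\iint\frac{e^{\operatorname{Re}\phi(w)-\operatorname{Re}\phi(z)+C|\operatorname{Re}z-x_*|/b}}{|w-z|}\,|dz|\,|dw|.\tag{B.1}$$
We must show that this is $o(b)$. Note that $\phi'(z_*)=0$ and
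$$\kappa:=\operatorname{Re}\phi''(z_*)=2b^2\sum|z_*-y_j|^{-4}\ge b^{-1/10}.$$

On the vertical line, $\operatorname{Re}\phi(x_*+iy)$ is a concave function of $y^2$, with its maximum at $y^2=b^2$. Its second derivative in $y^2$ is at most $-c\kappa/b^2$ for $|y|\le2b$. Hence
$$\operatorname{Re}\phi(x_*+iy)\le\operatorname{Re}\phi(z_*)-c\kappa(|y|-b)^2.$$

On the graph, $\phi'$ is real, and $\frac d{dx}\operatorname{Re}\phi(z(x))=\phi'(z(x))$. Where $b(x)=0$, we have $\phi''\ge0$. Where $b(x)>0$, we have $|\phi''|\le2$ and
$$\frac d{dx}\phi'(z(x))=\frac{|\phi''|^2}{\operatorname{Re}\phi''}>0,\qquad b'(x)=-\frac{\operatorname{Im}\phi''}{\operatorname{Re}\phi''}.$$
So $\operatorname{Re}\phi(z(x))$ is convex.

Since $|\phi'''|\le C/b$ for $|z-z_*|\le b/2$, we have $\operatorname{Re}\phi''\ge\kappa/2$ for $|z-z_*|\le c\kappa b$. In this disk $|b'|\le4/\kappa$, so the graph stays in it for $|x-x_*|\le x_1:=c'\kappa^2b$. Consequently,
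$$\operatorname{Re}\phi(z(x))\ge\operatorname{Re}\phi(z_*)+\tfrac\kappa4|x-x_*|\min(|x-x_*|,x_1).$$

The $w$ integral in (B.1) contributes at most $C(\kappa^{-1/2}+\log_+|x-x_*|^{-1})$. The region $|x-x_*|\le x_1$, where $|dz|\le C\kappa^{-1}dx$, therefore contributes $O(\kappa^{-2})=o(b)$.

The contour lies on an algebraic curve of degree $2p$, within the strip $|\operatorname{Im}z|\le\sqrt p$. By Crofton's formula, its length over a unit interval is at most $Cp^{3/2}\le b^C$. Since $\kappa x_1\ge cb^{7/10}$, the region $|x-x_*|>x_1$ contributes $o(1)$.

Thus the rescaled kernel converges locally uniformly to the sine kernel, which implies convergence of the point processes. ∎
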